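# The Steinberg Scheme and Conormal Varieties on the Affine Grassmannian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex semisimple group, we prove that the Steinberg variety, with the scheme structure given by its natural equations, is Cohen–Macaulay. This follows from a description of the ideals of certain unions of deformed conormal varieties: they are generated by equivariant Schubert classes. We then determine, for every reductive group, all points of the conormal variety of any spherical Schubert variety in the affine Grassmannian. In type A, this yields rank conditions for the conormal variety of each nilpotent conjugacy class.

---

The ground field is $\mathbb C$. Let $G$ be a connected semisimple group, with Borel subgroup $B$, maximal torus $T$, Weyl group $W$ and flag variety $\mathcal B$. The Springer map $T^*\mathcal B\to\mathfrak g$ defines the *Steinberg scheme*
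$$\mathrm{St}=T^*\mathcal B\times_{\mathfrak g}T^*\mathcal B .$$
Its irreducible components are the conormal varieties of the $G$-orbit closures in $\mathcal B\times\mathcal B$. It is cut out by $\dim G$ equations but has codimension $\dim G-\operatorname{rk}G$, and it is usually not reduced. Nevertheless, we have the following.

**Theorem A.** *The scheme $\mathrm{St}$ is Cohen–Macaulay.*

In particular, $\mathrm{St}$ has no embedded components. Corollary 2.4 computes its multiplicity along each conormal variety.

The proof uses the Grothendieck–Springer deformation $Z$ of $\mathrm{St}$, whose components $Z_w$ are indexed by $W$ (see §1). Polynomial representatives of the equivariant Schubert classes define functions $\sigma_w$ on $Z$. Call $I\subset W$ an *upper set* if $w\in I$ and $v\ge w$ imply $v\in I$.

**Theorem B.** *Let $I$ be an upper set. The reduced union $Z_I=\bigcup_{w\in I}Z_w$ is Cohen–Macaulay, and its ideal in $\mathcal O_Z$ is generated by the $\sigma_w$ with $w\notin I$.*

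The main input is the theorem of Bezrukavnikov and Riche [BR] that each $Z_w$ is normal and Cohen–Macaulay. It gives a Cohen–Macaulay subscheme of $\mathrm{St}$ with the same support as $\mathrm{St}$. What we add is the equations, which show that this subscheme is all of $\mathrm{St}$. Our induction imitates the familiar filtration of equivariant cohomology by Schubert classes.

Knutson [K] conjectured equations of a similar kind for the components of his upper-upper scheme. A closely related theorem of Davis and Vilonen [DV], whose statement they attribute to Bezrukavnikov, identifies $\mathcal O_Z$ with the associated graded of a Hodge filtration.

Next, we turn to individual conormal varieties. Singh [Si] gave set-theoretic equations for those of Schubert varieties in the usual and symplectic Grassmannians, and conjectured a type-independent description for cominuscule Grassmannians. We treat the affine analogue of these spaces, the affine Grassmannian, in all types.

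Let $G$ now be reductive, and put $\mathcal O=\mathbb C[[z]]$. For a coweight $\lambda$, let $X_\lambda^G\subset\mathrm{Gr}_G$ be the closure of the orbit $G(\mathcal O)z^\lambda$. A conormal vector to a $G(\mathcal O)$-orbit is a pair $(L,\xi)$, where $\xi\in\mathfrak g(\mathcal O)$ stabilizes $L\in\mathrm{Gr}_G$. Lemma 3.2 shows that every such pair is $G(\mathcal O)$-conjugate to one in *standard position*. This means that the semisimple part $s$ of $\xi(0)$ lies in $\mathfrak t$, and that $\xi\in\mathfrak m(\mathcal O)$ and $L\in\mathrm{Gr}_M$, where $M=Z_G(s)$.

**Theorem C.** *A pair $(L,\xi)$ in standard position belongs to the conormal variety of $X_\lambda^G$ if and only if $L\in X^M_{w\lambda}$ for some $w\in W$.*

These conormal varieties occur in the characteristic cycles computed by Evens and Mirković [EM]. They are also the components of the variety of triples of [BFM]. For the varieties $Z_w$ in finite type, reduction to Levi subgroups appears in the work of Mowlavi [M].

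For a partition $\lambda=(\lambda_1,\dots,\lambda_l)$ of $n$, let $O_\lambda$ be the class of nilpotent matrices of Jordan type $\lambda$. Its conormal variety is
$$N_\lambda=\overline{\{(x,y)\in O_\lambda\times\mathfrak{gl}_n \mid [x,y]=0\}} .$$

**Theorem D.** *A pair of matrices $(x,y)$ belongs to $N_\lambda$ if and only if $[x,y]=0$ and there exist $t_1,\dots,t_l\in\mathbb C$ such that*
$$\operatorname{rk}\Big(x^j\prod_{i\notin S}(y-t_i)^{\lambda_i}\Big)\le\sum_{i\in S}\max(\lambda_i-j,0)\tag{$*$}$$
*for all $j\ge0$ and all $S\subset\{1,\dots,l\}$.*

Both halves of the paper use the same mechanism. The components are spread over $\mathfrak t$, and over a root hyperplane one of them falls into another. This can be checked in semisimple rank one.

Theorems A and B are scheme-theoretic. Theorems C and D are only set-theoretic: we do not determine the ideals or the singularities of these conormal varieties.

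## 1. Deformed Conormal Varieties

In this section and the next, $G$ is semisimple of rank $r$. We write $\mathfrak u$ for the nilradical of $\mathfrak b$.

### 1.1. The Variety $Z$

Let
$$\tilde{\mathfrak g}=\{(gB,x)\in\mathcal B\times\mathfrak g\mid \mathrm{Ad}(g^{-1})x\in\mathfrak b\},$$
and let $\nu:\tilde{\mathfrak g}\to\mathfrak t$ send $(gB,x)$ to $\mathrm{Ad}(g^{-1})x \bmod\mathfrak u$. The map $\nu$ is smooth, and its zero fibre is $T^*\mathcal B$. Put $Z=\tilde{\mathfrak g}\times_{\mathfrak g}\tilde{\mathfrak g}$, with the two induced maps $\nu_1,\nu_2:Z\to\mathfrak t$. As schemes,
$$\mathrm{St}=Z\cap\{\nu_1=\nu_2=0\}.$$

Let $Z_w^\circ$ be the part of $Z$ lying over the orbit $G\cdot(B,wB)$. It is a vector bundle with fibre $\mathfrak b\cap\mathrm{Ad}(w)\mathfrak b$, and its dimension is $\dim G$. On $Z_w^\circ$, the map $\nu_1$ is smooth and $\nu_2=w^{-1}\nu_1$. It follows that every fibre of $\nu_1:Z\to\mathfrak t$ has dimension $\dim G-r$.

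Let $Z_w$ be the closure of $Z_w^\circ$. It is contained in $\bigcup_{v\le w}Z_v^\circ$.

**Proposition 1.2** ([BR, §2], [BHS, §§2.2–2.4]).

1. *The scheme $Z$ is reduced, and its irreducible components are the $Z_w$.*
2. *Each $Z_w$ is normal and Cohen–Macaulay.*
3. *The cycle of the scheme $Z_{w_0}\cap\{\nu_1=0\}$ is $\sum_v P_{e,w_0v}(1)\,\mathrm{CC}(\mathrm{IC}_v)$.*

Here $w_0$ is the longest element and $P$ denotes the Kazhdan–Lusztig polynomial. The cycle $\mathrm{CC}(\mathrm{IC}_v)$ is the characteristic cycle of the intersection complex of $\overline{G\cdot(B,vB)}$.

### 1.3. Schubert Classes

Borel's presentation is a surjection $\mathbb C[\mathfrak t\times\mathfrak t]\to H_T^*(\mathcal B)$. Under it, restriction to the fixed point $vB$ is given by $f\mapsto f(t,v^{-1}t)$. Choose a polynomial $\sigma_w$ representing the class of $\overline{BwB}/B$. Then
$$\sigma_w(t,v^{-1}t)=0\ \text{ unless } v\le w,\qquad \sigma_w(t,w^{-1}t)=\pm\prod_{\alpha>0,\ s_\alpha w>w}\alpha(t).\tag{1.4}$$
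The second expression is the product of the normal weights of the Schubert cell at $wB$. We also write $\sigma_w$ for the function $\sigma_w(\nu_1,\nu_2)$ on $Z$.

## 2. Defining Equations and the Steinberg Scheme

**Lemma 2.1.** *Let $\alpha$ be a positive root with $s_\alpha w>w$. The divisor of $\alpha\circ\nu_1$ on $Z_w$ is a prime divisor $D_\alpha$, with multiplicity one. It dominates $\ker\alpha$ and is contained in $Z_{s_\alpha w}$.*

*Proof.* The fibres of $\nu_1$ have dimension $\dim G-r$. Hence every component of $Z_w\cap\{\alpha\circ\nu_1=0\}$ dominates $\ker\alpha$. We may therefore work over
$$\mathfrak t^\circ=\{t\in\mathfrak t\mid\beta(t)\ne0\text{ for all roots }\beta\ne\pm\alpha\}.$$

Suppose a point of $Z_w$ over $t\in\mathfrak t^\circ$ lies in $Z_v^\circ$. Then $v\le w$ and $v^{-1}t=w^{-1}t$. The stabilizer of $t$ in $W$ is generated by reflections, so $v\in\{w,s_\alpha w\}$. Since $s_\alpha w>w$, we get $v=w$.

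Thus $Z_w$ and $Z_w^\circ$ agree over $\mathfrak t^\circ$. On the vector bundle $Z_w^\circ$, the function $\alpha\circ\nu_1$ is a nonzero linear form on each fibre. This proves all the claims except the inclusion.

A general point of $D_\alpha$ is $G$-conjugate to $(B,wB,x)$, where $x\in t+(\mathfrak u\cap\mathrm{Ad}(w)\mathfrak u)$ and $t\in\mathfrak t^\circ\cap\ker\alpha$. After conjugating by $B\cap wBw^{-1}$, we may assume that the semisimple part of $x$ is $t$. The nilpotent part then centralizes $t$, so $x=t+ce_\alpha$ for some scalar $c$.

Let $(e_\alpha,h_\alpha,f_\alpha)$ be an $\mathfrak{sl}_2$-triple, and set
$$g_\epsilon=\exp(\epsilon f_\alpha),\qquad x_\epsilon=t+c\big(e_\alpha-\tfrac\epsilon2h_\alpha\big).$$
We have $x_\epsilon\in\mathfrak b$. Since $w^{-1}\alpha>0$, we also have
$$\mathrm{Ad}(g_\epsilon^{-1})x_\epsilon=t+c\big(e_\alpha+\tfrac\epsilon2h_\alpha\big)\in\mathrm{Ad}(w)\mathfrak b .$$
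For $\epsilon\ne0$, the element $g_\epsilon$ lies in $U_\alpha s_\alpha TU_\alpha$, and the root subgroup $U_\alpha$ fixes $wB$. Hence $(B,g_\epsilon wB,x_\epsilon)\in Z^\circ_{s_\alpha w}$. Letting $\epsilon\to0$ gives $(B,wB,x)\in Z_{s_\alpha w}$. ∎

**Lemma 2.2.** *Let $I'$ be an upper set, let $w$ be a minimal element of $I'$, and put $I=I'\setminus\{w\}$. There is an exact sequence*
$$0\longrightarrow\mathcal O_{Z_w}\xrightarrow{\ \sigma_w\ }\mathcal O_{Z_{I'}}\longrightarrow\mathcal O_{Z_I}\longrightarrow0 .$$

*Proof.* No element $v\in I$ satisfies $v\le w$. By (1.4), the function $\sigma_w$ vanishes on $Z_I$ and is nonzero on $Z_w$. So the first arrow is well defined and injective, and the composite of the two arrows is zero.

Let $f$ be a local function on $Z_{I'}$ that vanishes on $Z_I$. If $s_\alpha w>w$, then $s_\alpha w\in I$, so $f$ vanishes on $D_\alpha$ by Lemma 2.1. The divisors $D_\alpha$ are distinct, because they dominate distinct hyperplanes. By (1.4) and Lemma 2.1, their sum is the divisor of $\sigma_w|_{Z_w}$.

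Since $Z_w$ is normal, $f|_{Z_w}=h\sigma_w$ for a regular function $h$ on $Z_w$. Then $f-h\sigma_w$ vanishes on every component of the reduced scheme $Z_{I'}$, so it is zero. ∎

*Proof of Theorem B.* An extension of two Cohen–Macaulay modules of the same dimension is Cohen–Macaulay. So $Z_I$ is Cohen–Macaulay, by Lemma 2.2, Proposition 1.2(2) and induction on $|I|$.

For the ideal, we use descending induction on $|I|$. If $I=W$, the ideal is zero by Proposition 1.2(1). Otherwise, choose $w$ maximal in $W\setminus I$. Then $I'=I\cup\{w\}$ is an upper set in which $w$ is minimal. By Lemma 2.2, the ideal of $Z_I$ is generated by $\sigma_w$ together with the ideal of $Z_{I'}$. ∎

**Corollary 2.3.** *As schemes, $Z_{w_0}=Z\cap\{\nu_2=w_0\nu_1\}$.*

*Proof.* The equations $\nu_2=w_0\nu_1$ hold on $Z_{w_0}$. Conversely, for $w\ne w_0$, the polynomial $\sigma_w$ vanishes on the linear subspace $\{t_2=w_0t_1\}$ of $\mathfrak t\times\mathfrak t$, by (1.4). It therefore lies in the ideal generated by the coordinates of $t_2-w_0t_1$. Now apply Theorem B to $I=\{w_0\}$. ∎

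*Proof of Theorem A.* By Corollary 2.3, we have equalities of schemes
$$\mathrm{St}=Z\cap\{\nu_2=w_0\nu_1\}\cap\{\nu_1=0\}=Z_{w_0}\cap\{\nu_1=0\}.$$
This subscheme of the Cohen–Macaulay variety $Z_{w_0}$ has codimension $r$ and is defined by $r$ equations. Hence it is Cohen–Macaulay. ∎

Combining the last equality with Proposition 1.2(3), we obtain the multiplicities.

**Corollary 2.4.** *The cycle of $\mathrm{St}$ is $\sum_{v}P_{e,w_0v}(1)\,\mathrm{CC}(\mathrm{IC}_v)$.*

For example, $\mathrm{St}$ is not reduced for $SL_4$, since $P_{e,3412}(1)=2$.

## 3. Conormal Varieties on the Affine Grassmannian

From now on, $G$ is connected reductive of rank $r$. Put $\mathcal K=\mathbb C((z))$ and $\mathrm{Gr}_G=G(\mathcal K)/G(\mathcal O)$. All spaces carry the reduced structure.

For $L=gG(\mathcal O)$, put $\mathfrak g_L=\mathrm{Ad}(g)\mathfrak g(\mathcal O)$. A nondegenerate invariant form and the residue identify $T_L^*\mathrm{Gr}_G$ with $\mathfrak g_L$. The conormal space to the $G(\mathcal O)$-orbit of $L$ is then $\mathfrak g_L\cap\mathfrak g(\mathcal O)$.

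To stay in finite dimensions, fix a $G(\mathcal O)$-stable projective subvariety $X\subset\mathrm{Gr}_G$ containing all the Schubert varieties under discussion. Choose $N\ge1$ such that $G(\mathcal O)$ acts on $X$ through $G_N=G(\mathcal O/z^N)$. Then $z^N\mathfrak g(\mathcal O)\subset\mathfrak g_L$ for all $L\in X$, so nothing is lost by taking $\xi$ modulo $z^N$. Set
$$\mathcal R=\{(L,\xi)\in X\times\mathfrak g(\mathcal O/z^N)\mid\xi\in\mathfrak g_L\}.$$

The part $\Lambda_\lambda^\circ$ of $\mathcal R$ over $G(\mathcal O)z^\lambda$ is a vector bundle. Its dimension is $d=N\dim G$, independently of $\lambda$. Its closure $\Lambda_\lambda$ is the conormal variety of $X_\lambda^G$.

### 3.1. Labelling the Eigenvalues

Let $\chi:\mathfrak g\to\mathfrak t/W$ be the adjoint quotient, and put
$$\tilde{\mathcal R}=\{(L,\xi,t)\in\mathcal R\times\mathfrak t\mid\chi(\xi(0))=\chi(t)\}.$$
This variety is finite over $\mathcal R$. The group $G_N$ acts on $(L,\xi)$, and $W$ acts on $t$.

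*The fibres of $\tilde{\mathcal R}\to\mathfrak t$ have dimension $d-r$.* Indeed, evaluation at $z=0$ maps each fibre of the vector bundle $\Lambda_\mu^\circ$ linearly onto a parabolic subalgebra. On that subalgebra, $\chi$ factors through the Levi quotient, so its fibres have codimension $r$ by Kostant's theorem.

For any coweight $\lambda$, let $\tilde\Lambda_\lambda$ be the closure of
$$\tilde\Lambda_\lambda^{\rm reg}=G_N\cdot\{(z^\lambda,\xi,\xi(0))\mid\xi\in\mathfrak t(\mathcal O/z^N),\ \xi(0)\text{ regular}\}.$$
It is irreducible, and $w\tilde\Lambda_\lambda=\tilde\Lambda_{w\lambda}$.

Let $M\supset T$ be a Levi subgroup. A superscript $M$ denotes the same constructions for $M$, carried out over $X\cap\mathrm{Gr}_M$. Let $\mathfrak t_M^\circ\subset\mathfrak t$ be the open set on which no root of $\mathfrak g/\mathfrak m$ vanishes.

**Lemma 3.2.** *Over $\mathfrak t_M^\circ$, the action map $G_N\times\tilde{\mathcal R}^M\to\tilde{\mathcal R}$ is open and surjective. The preimage of $\tilde\Lambda_\lambda$ is $G_N\times\tilde\Lambda_\lambda^M$.*

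*Proof.* Let $\mathfrak m^\circ\subset\mathfrak m$ consist of the elements acting invertibly on $\mathfrak g/\mathfrak m$. The Jordan decomposition gives the standard isomorphism
$$G\times^M\mathfrak m^\circ\cong\mathfrak g\times_{\mathfrak t/W}(\mathfrak t_M^\circ/W_M),$$
and this variety is étale over $\mathfrak g$. The map on jets induced by an étale map is a base change of that map. It follows that the action map
$$G_N\times\big(\mathfrak m(\mathcal O/z^N)\times_{\mathfrak t/W_M}\mathfrak t_M^\circ\big)\longrightarrow\mathfrak g(\mathcal O/z^N)\times_{\mathfrak t/W}\mathfrak t_M^\circ$$
is a principal $M_N$-bundle.

We claim that the pullback of this bundle to $\tilde{\mathcal R}$ is the map in the lemma. This amounts to the following observation, which goes back to Kazhdan and Lusztig [KL]: if $\xi\in\mathfrak m(\mathcal O)\cap\mathfrak g_L$ and $\xi(0)\in\mathfrak m^\circ$, then $L\in\mathrm{Gr}_M$.

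To see this, choose a parabolic subgroup $MU$. By the Iwasawa decomposition, $L=muG(\mathcal O)$ with $m\in M(\mathcal K)$ and $u\in U(\mathcal K)$. Put $\eta=\mathrm{Ad}(m^{-1})\xi$. Since $\mathrm{Ad}(u^{-1})\eta\in\mathfrak g(\mathcal O)$, its Levi component $\eta$ lies in $\mathfrak m(\mathcal O)$. The determinant of $\mathrm{ad}\,\eta$ on $\mathrm{Lie}\,U$ equals that of $\mathrm{ad}\,\xi$, which is a unit. Hence $u'\mapsto\mathrm{Ad}(u'^{-1})\eta-\eta$ is an isomorphism $U\to\mathrm{Lie}\,U$ over $\mathcal O$. So $u\in U(\mathcal O)$, and $L\in\mathrm{Gr}_M$.

This proves the first assertion. Its case $M=T$ shows that, over regular $t$, the sets $\tilde\Lambda_\lambda^{\rm reg}$ partition $\tilde{\mathcal R}$. The same holds for $\tilde{\mathcal R}^M$, and the action map respects the two partitions. Preimages under an open map commute with closures, so the second assertion follows. ∎

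The pairs with $\xi(0)$ regular semisimple are dense in $\Lambda_\lambda^\circ$. By Lemma 3.2 for $M=T$, they form the image of $\tilde\Lambda_\lambda^{\rm reg}$. Consequently:

**(3.3)** *The map $\tilde\Lambda_\lambda\to\Lambda_\lambda$ is finite and surjective. In particular, $\dim\tilde\Lambda_\lambda=d$. The preimage of $\Lambda_\lambda$ in $\tilde{\mathcal R}$ is $\bigcup_{w\in W}\tilde\Lambda_{w\lambda}$.*

## 4. A Type-Independent Description

We begin with semisimple rank one.

**Lemma 4.1.** *Suppose $G$ has semisimple rank one. Let $(L,\xi)\in\mathcal R$ with $L\in X_\lambda^G$, and assume that the semisimple part of $\xi(0)$ is central. Then $(L,\xi)\in\Lambda_\lambda$.*

*Proof.* The statement depends only on the adjoint group. So we may take $G=GL_2$ and $\lambda=(n,0)$, with $n\ge1$. Then $X_\lambda^G$ is the variety of lattices $L\subset\mathcal O^2$ of colength $n$. Its open orbit consists of those $L$ for which $\mathcal O^2/L$ is a cyclic $\mathcal O$-module.

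Fix $L$. As $\xi$ ranges over the elements stabilizing $L$, the matrix $\xi(0)$ ranges over a Borel subalgebra or over all of $\mathfrak{gl}_2$. So, among the $\xi$ satisfying the hypothesis, those with $\xi(0)$ non-scalar are dense. Subtracting a scalar, we may assume that $\xi(0)$ is regular nilpotent.

Then $\xi$ has a cyclic vector. Write $\xi^2=a+b\xi$ with $a,b\in\mathcal O$. We may identify $\mathcal O^2$ with $\mathcal O[y]/(y^2-by-a)$, with $\xi$ acting as $y$. Then $\mathcal O^2/L=\mathcal O[y]/J$ for an ideal $J$ of colength $n$, supported at $z=y=0$.

By Briançon's theorem [Br], the variety of all ideals of colength $n$ supported at the origin of the plane is irreducible. Those whose quotient is generated by $1$ as an $\mathcal O$-module form a nonempty open subset. So $J$ is the member $J_0$ of a flat family $J_\epsilon$ over a smooth curve, whose general member satisfies $\mathcal O[y]/J_\epsilon\cong\mathcal O/z^n$.

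Consider the map of vector bundles
$$q_\epsilon:(\mathcal O/z^N)\cdot1\oplus(\mathcal O/z^N)\cdot y\longrightarrow\mathcal O[y]/J_\epsilon .$$
It is surjective at $\epsilon=0$, and hence nearby. We can therefore lift the section $y^2$ to a local section $a_\epsilon+b_\epsilon y$, with $a_0=a$ and $b_0=b$.

Define $\xi_\epsilon$ by $1\mapsto y$ and $y\mapsto a_\epsilon+b_\epsilon y$. The map $q_\epsilon$ intertwines $\xi_\epsilon$ with multiplication by $y$. Hence $\xi_\epsilon$ stabilizes the lattice $L_\epsilon$ defined by $\ker q_\epsilon$. For general $\epsilon$, the pair $(L_\epsilon,\xi_\epsilon)$ lies in $\Lambda_\lambda^\circ$, and $(L_0,\xi_0)=(L,\xi)$. ∎

The next lemma is the affine counterpart of Lemma 2.1.

**Lemma 4.2.** *Let $\mu$ be a dominant coweight and $\alpha$ a positive root. Then*
$$\tilde\Lambda_\mu\cap\{\alpha(t)=0\}\subset\tilde\Lambda_{\mu+\alpha^\vee}.$$

*Proof.* Each component of the left side has dimension $d-1$. The fibres over $\mathfrak t$ have dimension at most $d-r$, so each component dominates $\ker\alpha$.

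Let $M$ be the Levi subgroup with roots $\pm\alpha$. It suffices to prove the inclusion over $\mathfrak t_M^\circ$. By Lemma 3.2, we may then replace $G$ by $M$.

Let $(L,\xi,t)\in\tilde\Lambda_\mu^M$, with $\alpha(t)=0$. Since $\langle\alpha,\mu\rangle\ge0$, we have $L\in X_\mu^M\subset X^M_{\mu+\alpha^\vee}$. Lemma 4.1 gives $(L,\xi)\in\Lambda^M_{\mu+\alpha^\vee}$. The element $t$ is fixed by $W_M$, so $(L,\xi,t)$ is the only point of $\tilde{\mathcal R}^M$ above $(L,\xi)$. By (3.3), it lies in $\tilde\Lambda^M_{\mu+\alpha^\vee}$. ∎

**Proposition 4.3.** *Lemma 4.1 holds for every reductive group $G$.*

*Proof.* We may assume that $\lambda$ is dominant. Let $s$ be the semisimple part of $\xi(0)$, which is central. Let $\mu\le\lambda$ be the dominant coweight with $L\in G(\mathcal O)z^\mu$. The only point above $(L,\xi)$ is $(L,\xi,s)$, so this point lies in $\tilde\Lambda_\mu$ by (3.3).

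By a theorem of Stembridge [St], there is a chain of dominant coweights
$$\mu=\mu_0<\mu_1<\dots<\mu_k=\lambda$$
whose successive differences are positive coroots. All roots vanish at $s$. Applying Lemma 4.2 at each step gives $(L,\xi,s)\in\tilde\Lambda_\lambda$. ∎

*Proof of Theorem C.* Let $(L,\xi)\in\mathcal R$. Choose $s\in\mathfrak t$ conjugate to the semisimple part of $\xi(0)$, and put $M=Z_G(s)$. Then $s\in\mathfrak t_M^\circ$. By Lemma 3.2, we can conjugate $(L,\xi,s)$ into $\tilde{\mathcal R}^M$, which puts $(L,\xi)$ in standard position.

By (3.3) and Lemma 3.2,
$$(L,\xi)\in\Lambda_\lambda\iff(L,\xi,s)\in\tilde\Lambda^M_{w\lambda}\ \text{ for some }w\in W .$$
Since $s$ is central in $\mathfrak m$, the condition on the right says that $(L,\xi)\in\Lambda^M_{w\lambda}$ for some $w$. By Proposition 4.3 applied to $M$, this holds exactly when $L\in X^M_{w\lambda}$ for some $w$. ∎

## 5. Nilpotent Conjugacy Classes

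Let $G=GL_n$. We regard a partition $\lambda$ of $n$ as a coweight by appending zeros.

**Proposition 5.1.** *Let $x$ be nilpotent, let $y$ commute with $x$, and let $\mathbb C^n=\bigoplus_tV_t$ be the decomposition into generalized eigenspaces of $y$. Then $(x,y)\in N_\lambda$ if and only if the parts of $\lambda$ can be distributed into partitions $\lambda^{(t)}$ of $\dim V_t$, such that $\lambda^{(t)}$ dominates the Jordan type of $x|_{V_t}$ for every $t$.*

*Proof.* We use Lusztig's embedding $x\mapsto L_x=(z-x)\mathcal O^n$ of the nilpotent cone in $\mathrm{Gr}_G$ [L]. The quotient $\mathcal O^n/L_x$ is $\mathbb C^n$, with $z$ acting as $x$. So $L_x\in G(\mathcal O)z^\lambda$ if and only if $x\in O_\lambda$.

If $\xi\in\mathfrak g(\mathcal O)$ stabilizes $L_x$, it induces an endomorphism $\bar\xi$ of $\mathbb C^n$ commuting with $x$. Conversely, a constant matrix $y$ commuting with $x$ stabilizes $L_x$, and $\bar y=y$.

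The morphisms $(L_x,\xi)\mapsto(x,\bar\xi)$ and $(x,y)\mapsto(L_x,y)$ preserve the loci lying over $O_\lambda$, and hence preserve their closures. Therefore $(x,y)\in N_\lambda$ if and only if $(L_x,y)\in\Lambda_\lambda$.

In a basis adapted to the $V_t$, the pair $(L_x,y)$ is in standard position, with $M=\prod_tGL(V_t)$. The closure order for each factor of $M$ is the dominance order. The claim now follows from Theorem C. ∎

*Proof of Theorem D.* Let $Y^\circ$ be the set of tuples $(x,y,t_1,\dots,t_l)$ obtained as follows. The matrices $x$ and $y$ commute and preserve a decomposition $\mathbb C^n=\bigoplus_iE_i$ with $\dim E_i=\lambda_i$. On $E_i$, the operator $x$ is a single nilpotent Jordan block and $y-t_i$ is nilpotent.

On $Y^\circ$, the product $\prod_{i\notin S}(y-t_i)^{\lambda_i}$ kills $E_i$ for every $i\notin S$. Hence $(*)$ holds on $Y^\circ$, and therefore on its closure $Y$.

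The projection of $Y$ to pairs $(x,y)$ is finite, because the $t_i$ are eigenvalues of $y$. For $x\in O_\lambda$, a general element of the centralizer of $x$ has $l$ distinct eigenvalues. So the image of $Y^\circ$ is dense in $N_\lambda$, and $Y$ maps onto $N_\lambda$. This proves that the conditions are necessary.

Conversely, suppose that $[x,y]=0$ and that $(*)$ holds. Taking $S=\{1,\dots,l\}$ shows that $x$ is nilpotent. For an eigenvalue $t$ of $y$, take $S=\{i\mid t_i=t\}$. The product $\prod_{i\notin S}(y-t_i)^{\lambda_i}$ is then invertible on $V_t$, so
$$\operatorname{rk}(x^j|_{V_t})\le\sum_{t_i=t}\max(\lambda_i-j,0)\qquad\text{for all } j\ge0 .$$

For $j=0$, this reads $\dim V_t\le\sum_{t_i=t}\lambda_i$. Summing over $t$ shows that equality holds for each $t$. The inequalities for $j\ge1$ then say that the partition $(\lambda_i)_{t_i=t}$ dominates the Jordan type of $x|_{V_t}$. By Proposition 5.1, $(x,y)\in N_\lambda$. ∎

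**Corollary 5.2.** *Every pair of commuting nilpotent matrices $(x,y)$ with $x\in\overline{O_\lambda}$ is a limit of commuting pairs $(x',y')$ with $x'\in O_\lambda$.*

For $\lambda=(n)$, this recovers Baranovsky's theorem [Ba] that the variety of commuting nilpotent pairs is irreducible.

**Example 5.3.** Singh's conjecture [Si] says that a conormal variety on a cominuscule Grassmannian is determined by its two projections. The analogous statement fails for $N_\lambda$, even among commuting pairs.

Take $\lambda=(3,1,1)$, and let $y$ be semisimple, with eigenspaces of dimensions $3$ and $2$. Let $x$ preserve these eigenspaces, with Jordan types $(2,1)$ and $(2)$ respectively. By Proposition 5.1, both $(x,0)$ and $(0,y)$ belong to $N_\lambda$.

The only distribution of the parts of $\lambda$ compatible with $y$ is $(3),(1,1)$. Since $(1,1)$ does not dominate $(2)$, the commuting pair $(x,y)$ does not belong to $N_\lambda$.
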